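\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\vH}{\vec{H}}
\newcommand{\vI}{\vec{\mathbb I}}
\newcommand{\vF}{\vec{F}}
\newcommand{\vX}{\vec{X}}
\newcommand{\dist}{\mathrm{dist}}

\title{Energy Quantization of closed Willmore surfaces\\ by a dilation argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the energy quantization theorem of Laurain and Rivi\`ere for closed Willmore surfaces in $\R^m$ with degenerating conformal classes. The proof shows that their hypothesis on the residues can be dropped: a bound on the energy is enough. The argument takes place in the ambient space and rests on one variation, which dilates the part of the surface lying outside a sphere.
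\end{abstract}

\section*{Introduction}

A sequence of solutions of a conformally invariant problem with bounded energy typically splits into finitely many smooth limits, joined by long annuli called \emph{necks}. The energy is \emph{quantized} if the necks carry none of it in the limit. We consider this question for the Willmore energy
\[
W(\vP)=\int_\Sigma|\vH|^2\,dvol
\]
of an immersion $\vP$ of a closed surface $\Sigma$ into $\R^m$, $m\ge3$, with mean curvature vector $\vH$. The critical points of $W$ are the Willmore immersions.

Bernard and Rivi\`ere \cite{BR} proved quantization when the conformal classes stay in a compact subset of the moduli space. Laurain and Rivi\`ere \cite{LR} allowed the classes to degenerate. They assumed that $\vec c_1^{\,k}/\sqrt{l_k}\to0$ for each pinching geodesic, where $l_k$ is its length and $\vec c_1^{\,k}$ is the residue along it associated with rotations. Their proof uses conservation laws and integrability by compensation in Lorentz spaces. Li and Yin \cite{LY1}, and Li, Yin and Zhou \cite{LYZ}, replaced these estimates by three-circle inequalities, and \cite{LYZ} expresses the energy of a neck in terms of the rotation residue. Li and Qi \cite{LQ} placed that method in a general theory of almost harmonic functions on cylinders. For $m=3$, Martino \cite{Ma} obtained quantization under a bound on the Morse index.

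Our main result is the main theorem of \cite{LR} with no assumption on the residues. To our knowledge it is new in this form.

\begin{thm}\label{main}
Let $\Sigma$ be a closed connected oriented surface. Let $h_k$ be metrics of constant curvature such that $(\Sigma,h_k)$ converges to a nodal surface with components $\tilde\Sigma^1,\dots,\tilde\Sigma^q$. Let $\vP_k:(\Sigma,h_k)\to\R^m$ be conformal Willmore immersions with
\[
\limsup_{k\to+\infty}W(\vP_k)<+\infty .
\]
Then there are branched immersions $\vP^l_\infty$ of $\tilde\Sigma^l$ into $\R^m$, possibly with ends, and finitely many branched immersions $\omega_j,\zeta_t:S^2\to\R^m$, all smooth and Willmore away from finitely many points, such that along a subsequence
\begin{equation}\label{identity}
\lim_{k\to+\infty}W(\vP_k)=\sum_{l=1}^qW(\vP^l_\infty)+\sum_jW(\omega_j)+\sum_t\big(W(\zeta_t)-4\pi m_t\big).
\end{equation}
Here $m_t$ is the multiplicity of $\zeta_t$ at the origin. Away from finitely many points, each of the maps $\vP^l_\infty$, $\omega_j$ and $\zeta_t/|\zeta_t|^2$ is a $C^\infty_{loc}$ limit of reparametrized, translated and dilated copies of $\vP_k$.
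\hfill$\Box$
\end{thm}

\begin{rem}\label{ends}
The statement in \cite{LR} does not specify how the $\vP^l_\infty$ are normalized and does not mention ends. We allow ends because a component which is small compared with an adjacent one is unbounded at its own scale. If one closes the ends by an inversion, the term $W(\vP^l_\infty)$ takes the same form as the terms in $\zeta_t$. As in \cite{BR}, a preliminary M\"obius transformation of the $\vP_k$ removes the ends of any one prescribed $\vP^l_\infty$, and so all of them when $q=1$. Both facts are checked in section \ref{final}.
\hfill$\Box$
\end{rem}

Theorem \ref{main} follows from a decay estimate for a single closed surface. Let $\vI$ be the second fundamental form and let $\perp$ denote the normal projection. For $x\in\R^m$ and $r>0$ set
\begin{equation}\label{defE}
E(x,r)=\int_{\{r/2<|\vP-x|<2r\}}\left(|\vI|^2+\frac{|(\vP-x)^\perp|^2}{|\vP-x|^4}\right)dvol .
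\end{equation}
This scale invariant quantity takes into account every sheet of the surface that meets the annulus.

\begin{thm}\label{decay}
For every $\Lambda>0$ there are $\eps,\gamma>0$, depending only on $m$ and $\Lambda$, with the following property. Let $\vP$ be a Willmore immersion of a closed surface into $\R^m$ with $\int|\vI|^2\,dvol\le\Lambda$. If $E(x,r)\le\eps$ for all $r\in[\alpha,\beta]$, then
\[
E(x,r)\le2\eps\,\max\left(\frac\alpha r,\frac r\beta\right)^{\gamma}\qquad\text{for all }r\in[\alpha,\beta].
\]
\hfill$\Box$
\end{thm}

Here is the idea. To first order a neck is the graph of a biharmonic function. The only such graphs whose scale invariant curvature neither grows nor decays are those of $\ell(z)\log|z|$ with $\ell$ linear, up to a linear term. They describe a tangent plane turning at constant speed in $\log|z|$. Turning through a small angle $\varphi$ over a logarithmic length $T$ costs energy about $\pi\varphi^2/T$, so lengthening the neck lowers the energy. On a closed surface we can lengthen all the necks crossing a given sphere at once, by dilating everything outside that sphere. All contributions have the same sign, so at a critical point each of them vanishes. Closedness is essential: \cite{LYZ} contains Willmore annuli on which no decay holds.

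The proof needs no conformal parametrization of the necks, no estimate of a conformal factor and no estimate of residues. It does not use the quantization theorem of \cite{BR}.

Proving decay by a blow-up to the linearized equation is a classical device of Simon \cite{Si2}. The closest earlier argument is that of Li and Yin \cite[Theorem 3.2]{LY2}. They linearize an embedded annulus in $\R^3$ to a biharmonic graph, and remove the mode $\ell(z)\log|z|$ by assuming that the residues vanish. The conservation law for dilations is due to Rivi\`ere \cite{Ri}, see also \cite{Be}. Its residue is the quantity $c_0$ of \cite{LR}, where it is treated as a quadratic error term. What we add is that this quadratic term has a sign on the critical mode, and that its sum over all sheets is zero. The choice of centres and scales in the target is of a kind familiar for minimal surfaces, see for instance \cite{BS}.

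Harmonic maps from degenerating surfaces can lose energy \cite{Pa,Zhu}. In that problem the conformal class is prescribed, so lengthening a collar is not an admissible variation.

\section{Preliminaries}

\subsection{Notations}

Immersions are smooth unless they are called branched. The operators $\nabla$, $\Delta$ and the measure $dvol$ refer to the induced metric $g$, so that $\Delta\vP=\mathrm{tr}_g\vI=2\vH$. The tangential projection is denoted by $\top$, and $B(x,r)$ is an open ball of $\R^m$. We have $2|\vH|^2\le|\vI|^2$, and on a closed surface the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\int_\Sigma|\vI|^2\,dvol=4W(\vP)-4\pi\chi(\Sigma).
\end{equation}

Consider a variation $\vP+\tau\vX$. Let indices denote derivatives and components in a $g$-orthonormal frame, with summation over repeated indices. Then $\dot g_{ij}=\langle\vX_i,\vP_j\rangle+\langle\vX_j,\vP_i\rangle$, and the derivative of $\vI=\nabla^2\vP$ is $\nabla^2\vX$ up to tangential terms. Hence a Willmore immersion satisfies
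\begin{equation}\label{var}
\int_\Sigma\Big(\langle\Delta\vX,\vH\rangle-2\langle\vX_i,\vP_j\rangle\langle\vI_{ij},\vH\rangle+|\vH|^2\langle\vX_i,\vP_i\rangle\Big)dvol=0
\end{equation}
for every smooth $\vX:\Sigma\to\R^m$ with compact support.

Let $\iota(y)=y/|y|^2$. The formula for a conformal change of the ambient metric gives, where $\vP\ne0$,
\begin{equation}\label{inv}
\begin{split}
|\vI_{\iota\circ\vP}|^2\,dvol_{\iota\circ\vP}&=\big|\vI+2|\vP|^{-2}\vP^\perp g\big|^2\,dvol,\\
|\vH_{\iota\circ\vP}|^2\,dvol_{\iota\circ\vP}&=\big|\vH+2|\vP|^{-2}\vP^\perp\big|^2\,dvol .
\end{split}
\end{equation}
The Willmore equation is invariant under $\iota$.

\subsection{Degenerating Riemann surfaces}\label{DM}

Let $Z$ be a compact connected nodal Riemann surface and let $Z^*$ be the complement of its nodes. Conformal structures $c_k$ on $\Sigma$ \emph{converge to $Z$} if there are compact sets $K_k$ exhausting $Z^*$, each obtained by removing a pair of discs at every node, and embeddings $\psi_k:K_k\to\Sigma$ such that
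\begin{itemize}
\item $\psi_k^*c_k$ converges in $C^\infty_{loc}(Z^*)$ to the complex structure of $Z$;
\item $\Sigma\setminus\psi_k(K_k)$ consists of one annulus for each node, joining the two corresponding boundary circles.
\end{itemize}

Mark $N$ points of $Z^*$ so that $Z$ becomes stable, and transport them by $\psi_k$. The convergence above is then convergence in the Deligne--Mumford space $\overline{\mathcal M}_{g,N}$, see \cite[Section 13]{RS} and \cite{Hu}. The forgetful map to $\overline{\mathcal M}_g$ is continuous and contracts only spheres \cite{Kn}. In genus one or zero we use $\overline{\mathcal M}_{1,1}$ or $\overline{\mathcal M}_{0,3}$ instead. It follows that, if the $c_k$ are the classes of the metrics $h_k$ of theorem \ref{main}, then \emph{the $\tilde\Sigma^l$ are components of $Z$, and all other components of $Z$ are spheres}.

\subsection{Previous results}

We use four standard results, none of which concerns necks.

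\begin{thm}[$\eps$-regularity, {\cite[Theorems 2.10 and 3.5]{KS1}}]\label{ereg}
There are $\eps_0\in(0,1)$ and constants $C_j$, depending only on $m$ and $j$, such that the following holds. If $\vP$ is a Willmore immersion of a closed surface and
\[
\delta^2:=\int_{\vP^{-1}(B(y,r))}|\vI|^2\,dvol\le\eps_0,
\]
then $|\nabla^j\vI|\le C_j\,\delta\,r^{-1-j}$ on $\vP^{-1}(B(y,r/2))$ for all $j\ge0$.
\hfill$\Box$
\end{thm}

\begin{thm}[Compactness, \cite{La}, {\cite[Theorem 1.3 and its version for open sets]{Br}}]\label{comp}
Let $\Omega\subset\R^m$ be open and let $\vP_k:M_k\to\Omega$ be proper immersions of surfaces without boundary. Assume that over each compact subset of $\Omega$ the area and each $|\nabla^j\vI_k|$ are bounded independently of $k$. Then a subsequence converges to a proper immersion $\vF:M\to\Omega$, with $M$ possibly disconnected or empty, in the following sense. There are embeddings $\psi_k$ into $M_k$ of open sets exhausting $M$ such that $\vP_k\circ\psi_k\to\vF$ in $C^\infty_{loc}$. Moreover, for each compact $K\subset\Omega$ there is a compact $K'\subset M$ with $\vP_k^{-1}(K)\subset\psi_k(K')$ for large $k$.
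\hfill$\Box$
\end{thm}

\begin{thm}[Branch points, {\cite[Theorem 3.1]{KL}}]\label{branch}
A conformal immersion $\vF$ of the punctured disc with finite area and $\vI\in L^2$ extends to a $W^{2,2}$ map of the disc. One has $|d\vF|=|z|^{d-1}e^{u}$ with $u$ continuous and $d\ge1$ an integer, the multiplicity at the puncture.
\hfill$\Box$
\end{thm}

A \emph{branched immersion} is a conformal immersion away from finitely many points of this kind. A \emph{branched immersion with ends} is the image of a branched immersion under an inversion.

\begin{thm}[Monotonicity, \cite{Si1}, {\cite[Appendix A]{KS2}}, {\cite[Section 3]{KL}}]\label{mono}
Let $\vP$ be a branched immersion of a closed surface, with total multiplicity $\Theta(x)\ge0$ at $x\in\R^m$. Then
\begin{equation}\label{simon}
\int\left|\vH+2\frac{(\vP-x)^\perp}{|\vP-x|^2}\right|^2dvol=W(\vP)-4\pi\Theta(x),
\end{equation}
and for all $r>0$
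\begin{equation}\label{area}
\mathrm{Area}\big(\vP^{-1}(B(x,r))\big)\le C\,W(\vP)\,r^2 .
\end{equation}
\hfill$\Box$
\end{thm}

In particular $W\ge4\pi$. By (\ref{simon}) and the triangle inequality we also have
\begin{equation}\label{perp}
\int\frac{|(\vP-x)^\perp|^2}{|\vP-x|^4}\,dvol\le W(\vP).
\end{equation}

\section{Detecting Bubbles and Necks}

\subsection{Annuli of small energy}

\begin{lemma}\label{point}
There is $\eps_1>0$, depending only on $m$, with the following property. Let $\vP$ be a Willmore immersion of a closed surface, and let $p$ be a point with $r:=|\vP(p)-x|>0$ and $\delta^2:=E(x,r)\le\eps_1$. Then, at $p$,
\[
|\nabla^j\vI|\le C_j\,\delta\,r^{-1-j}\quad(j\ge0),\qquad|(\vP-x)^\perp|\le C\delta r\le\frac r2 .
\]
In particular $p$ is not a critical point of $|\vP-x|$.
\hfill$\Box$
\end{lemma}

\noindent{\bf Proof of lemma \ref{point}.}
The ball $B(\vP(p),r/2)$ lies in the annulus of (\ref{defE}). Theorem \ref{ereg} therefore gives the first estimate on the whole geodesic disc $D$ of centre $p$ and radius $r/4$. For $\eps_1$ small, $D$ contains a graph over a flat disc of radius $cr$, so its area is at least $cr^2$. Hence $|(\vP-x)^\perp|\le C\delta r$ at some point of $D$, by (\ref{defE}). On $D$ the derivative of $(\vP-x)^\perp$ is bounded by $Cr|\vI|\le C\delta$. The second estimate follows.
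\hfill$\square$

\subsection{The decomposition}

The next statement is the usual splitting into bubbles and necks, carried out in the target. It makes no claim about the energy of the necks.

\begin{prop}\label{split}
Let $0<\eps\le\eps_1$, and let $\vP_k:\Sigma\to\R^m$ be Willmore immersions with $\int|\vI_k|^2\,dvol\le\Lambda$. The following holds along a subsequence.
\begin{enumerate}
\item[(i)] The induced conformal structures converge to a nodal surface $Z$. On each component $Z_v$ of $Z$, away from the nodes, suitable translates and dilates of $\vP_k\circ\psi_k$ converge in $C^\infty_{loc}$ to a conformal Willmore immersion $\vF_v$.
\item[(ii)] There are finitely many sequences of centres $x^i_k$ and radii $\alpha^i_k\ll\beta^i_k$ such that $E_k(x^i_k,r)\le\eps$ for $\alpha^i_k\le r\le\beta^i_k$, and
\begin{equation}\label{sum}
\lim_kW(\vP_k)=\sum_vW(\vF_v)+\lim_{R\to\infty}\lim_k\sum_i\int_{\{R\alpha^i_k\le|\vP_k-x^i_k|\le\beta^i_k/R\}}|\vH_k|^2\,dvol .
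\end{equation}
\end{enumerate}
\hfill$\Box$
\end{prop}

\noindent{\bf Proof of proposition \ref{split}.}
We pass to subsequences freely, and assume that $W(\vP_k)$ converges.

\medskip
\noindent{\bf Step 1: centres.}
Let $\mu_k$ be the image under $\vP_k$ of the measure $|\vI_k|^2\,dvol$. Its mass lies between $8\pi$ and $\Lambda$. For $y\in\vP_k(\Sigma)$ let $\sigma_k(y)$ be the largest $r$ with $\mu_k(B(y,r))\le\eps_0$, and let $B_y$ be the closed ball of centre $y$ and radius $\sigma_k(y)$. Then $\mu_k(B_y)\ge\eps_0$, and $\sigma_k^*:=\inf\sigma_k>0$.

Choose points $y^1,y^2,\dots$ successively. At each step consider the points $y$ for which $B_y$ misses the balls already chosen, and pick one where $\sigma_k$ is at most twice its infimum over these points. The process stops after at most $\Lambda/\eps_0$ steps. Call $X_k$ the set obtained.

Given $y$, let $B_{y^i}$ be the first chosen ball which meets $B_y$. Then $\sigma_k(y^i)\le2\sigma_k(y)$, so $\dist(y,X_k)\le3\sigma_k(y)$. Theorem \ref{ereg} gives
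\begin{equation}\label{curv}
|\nabla^j\vI_k|\le C_j\max\big(\dist(\vP_k,X_k),\,\sigma_k^*\big)^{-1-j}.
\end{equation}

\medskip
\noindent{\bf Step 2: scales.}
For each $x\in X_k$ choose a maximal family of radii $r$ with $E_k(x,r)>\eps$, any two of which differ by a factor at least $4$. The corresponding annuli are disjoint, so by (\ref{perp}) the family has at most $2\Lambda/\eps$ members. Every $r$ with $E_k(x,r)>\eps$ is within a factor $4$ of one of them.

List all these radii, the distances between distinct points of $X_k$, the number $\sigma_k^*$, and the diameter $D_k$ of $\vP_k(\Sigma)$. All entries are at most $2D_k$. We may assume that $X_k$ and the list have fixed cardinalities, and that the ratio of any two entries converges in $[0,+\infty]$. Keeping one entry from each class of comparable ones, we get scales
\[
D_k=\rho^1_k\gg\rho^2_k\gg\dots\gg\rho^n_k,\qquad\rho^n_k=O(\sigma_k^*).
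\]
For $1\le a\le n$, group together the points of $X_k$ at mutual distance $O(\rho^a_k)$, and let $X^a_k$ contain one point of each group. Thus $X^1_k$ is a single point, and distinct points of $X^{a+1}_k$ are at distance at least $c\rho^a_k$. Put $X^{n+1}_k=\emptyset$.

Fix $R\ge R_0$, with $R_0$ large, and then let $k$ be large. Define the \emph{bodies}
\[
B(x,R\rho^a_k)\setminus\bigcup_{x'\in X^{a+1}_k}\overline B(x',\rho^a_k/R),\qquad x\in X^a_k,
\]
and the \emph{shells}
\[
\{y:\ R\rho^{a+1}_k\le|y-x'|\le\rho^a_k/R\},\qquad x'\in X^{a+1}_k .
\]
By the separation of the centres, these sets partition a ball containing $\vP_k(\Sigma)$. By the choice of the scales, if $R_0$ is large enough,
\begin{equation}\label{small}
E_k(x',r)\le\eps\quad\text{for }x'\in X^{a+1}_k,\quad R_0\rho^{a+1}_k\le r\le\rho^a_k/R_0 .
\end{equation}
By lemma \ref{point}, $|\vP_k-x'|$ has no critical point over the shell centred at $x'$. The preimage of this shell is therefore a disjoint union of annuli, each joining the two boundary spheres. These annuli are the necks.

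\medskip
\noindent{\bf Step 3: limits of the bodies.}
Fix $a$ and $x_k\in X^a_k$. Let $P$ be the finite set of finite limits of $(x'_k-x_k)/\rho^a_k$, for $x'_k\in X^{a+1}_k$. By (\ref{curv}), (\ref{area}) and theorem \ref{comp}, the maps $(\vP_k-x_k)/\rho^a_k$ converge over $\R^m\setminus P$ to a proper Willmore immersion
\[
\vF:M\to\R^m\setminus P .
\]
The area bound passes to the limit. So does the last estimate of lemma \ref{point}, which applies by (\ref{small}). Hence $\log|\vF-p|$ has no critical point on $\{|\vF-p|<1/R_0\}$ for $p\in P$, and $\log|\vF|$ has none on $\{|\vF|>R_0\}$. Thus $M$ is a compact surface with finitely many half-cylinders attached.

On each half-cylinder, the part where the logarithm ranges over an interval of length $T\ge1$ contributes at most $CT$ to its Dirichlet integral, by the area bound. That part has conformal modulus at least $cT$, so the half-cylinder is conformally a punctured disc. We orient $M$ by means of the $\psi_k$. It is then a finite union of closed Riemann surfaces with finitely many punctures.

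\medskip
\noindent{\bf Step 4: gluing.}
The convergence is smooth and the boundary spheres are met transversally. So, for fixed $R>R_0$ and large $k$, the boundary circles of the preimage of a body correspond bijectively to the punctures of its limit. The necks pair these circles, and hence the punctures. We may assume that the pairing does not depend on $k$.

Identifying paired punctures defines $Z$, and the $\vF_v$ are the restrictions of the limits $\vF$ to their components. Letting $R=R_k$ tend to infinity slowly gives (i). For fixed $R$, the energy of $\vP_k$ over a body converges to that of $\vF$ over the limit body. Letting $R\to\infty$ gives (ii), with $\alpha^i_k=R_0\rho^{a+1}_k$ and $\beta^i_k=\rho^a_k/R_0$.
\hfill$\square$

\section{Estimates in Neck Regions}

\subsection{The dilation identity}

\begin{lemma}\label{dil}
If $\vP$ is a Willmore immersion of a closed surface $\Sigma$, then for every $\xi\in C^\infty(\Sigma)$
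\begin{equation}\label{poho}
\int_\Sigma\Big(\Delta\xi\,\langle\vP^\perp,\vH\rangle-2\langle\vI(\nabla\xi,\vP^\top),\vH\rangle+|\vH|^2\langle\nabla\xi,\vP^\top\rangle\Big)dvol=0 .
\end{equation}
\hfill$\Box$
\end{lemma}

\noindent{\bf Proof of lemma \ref{dil}.}
Take $\vX=\xi\vP$ in (\ref{var}). We have
\[
\langle\Delta\vX,\vH\rangle=\Delta\xi\,\langle\vP^\perp,\vH\rangle+2\xi|\vH|^2,\qquad\langle\vX_i,\vP_j\rangle=\xi_i\langle\vP,\vP_j\rangle+\xi\delta_{ij}.
\]
The terms without derivatives of $\xi$ add up to $(2-4+2)\xi|\vH|^2=0$.
\hfill$\square$

\subsection{The linearized neck}

Let $M_d=\{(r,\theta):r>0,\ \theta\in\R/2\pi d\Z\}$ be the $d$-fold cover of the punctured plane, with its flat metric, and let $z=re^{i\theta}$ be the covering map.

\begin{lemma}\label{liou}
Let $w:M_d\to\R^{m-2}$ satisfy $\Delta^2w=0$ and $|w-r\partial_rw|\le Cr$. Then
\[
w=\ell(z)\log r+\tilde\ell(z)
\]
for some linear maps $\ell,\tilde\ell:\R^2\to\R^{m-2}$. Consequently
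\begin{equation}\label{mode}
w-r\partial_rw=-\ell(z),\qquad\tfrac12\Delta w=\partial_r^2w=\frac{\ell(z)}{r^2}.
\end{equation}
\hfill$\Box$
\end{lemma}

\noindent{\bf Proof of lemma \ref{liou}.}
We have $|\partial_r(w/r)|\le C/r$, hence $|w|\le C'r(1+|\log r|)$ on all of $M_d$. For $\nu\in\frac1d\Z$, the Fourier coefficient of $e^{i\nu\theta}$ in $w$ solves an Euler equation in $r$ with characteristic polynomial
\[
Q_\nu(\lambda)=(\lambda^2-\nu^2)\big((\lambda-2)^2-\nu^2\big).
\]
It is thus a combination of functions $r^\lambda$ and $r^\lambda\log r$ with $Q_\nu(\lambda)=0$. The bound as $r\to0$ excludes $\lambda<1$, and the bound as $r\to\infty$ excludes $\lambda>1$. Since $Q_\nu(1)=(1-\nu^2)^2$, only $\nu=\pm1$ remains, and there $\lambda=1$ is a double root. This gives the form of $w$, and (\ref{mode}) follows by differentiation.
\hfill$\square$

\subsection{Proof of theorem \ref{decay}}

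We claim that there are $\eps>0$ and $L>1$, depending only on $m$ and $\Lambda$, such that
\begin{equation}\label{half}
S:=\sup_{r/L\le\rho\le Lr}E(x,\rho)\le\eps\quad\Longrightarrow\quad E(x,r)\le\frac S2 .
\end{equation}
Given this, induction yields $E(x,r)\le2^{-i}\eps$ for $L^i\alpha\le r\le\beta/L^i$. That is the theorem, with $\gamma=\log2/\log L$. The argument also applies to any smaller $\eps$.

Suppose that (\ref{half}) fails for $\eps=1/k$ and $L=k$, for every $k\ge2$. After translating and dilating, we get Willmore immersions $\vP_k$ of closed surfaces, with $\int|\vI_k|^2\,dvol\le\Lambda$, such that
\[
0<\delta_k^2:=E_k(0,1)\to0,\qquad E_k(0,\rho)\le2\delta_k^2\quad\text{for }1/k\le\rho\le k .
\]
For large $k$, lemma \ref{point} gives
\begin{equation}\label{ptk}
|\vP_k^\perp|\le C\delta_k|\vP_k|,\qquad|\nabla^j\vI_k|\le C_j\delta_k|\vP_k|^{-1-j}\qquad\text{on }\{1/k\le|\vP_k|\le k\}.
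\end{equation}

\medskip
\noindent{\bf Step 1: the sheets are graphs.}
By (\ref{ptk}), (\ref{area}) and theorem \ref{comp}, a subsequence converges over $\R^m\setminus\{0\}$ to a proper immersion $\vF$ with $\vI_{\vF}=0$ and $\vF^\perp=0$. Each component of the limit is a proper local diffeomorphism into a punctured plane through the origin, hence a copy of some $M_d$. By the area bound there are finitely many components $M_{d_1},\dots,M_{d_J}$. We call them sheets.

Fix a sheet and a point $p$ on it. Rotate $\R^m$ so that the tangent plane of $\vP_k$ at $\psi_k(p)$ is $\R^2\times\{0\}$. The rotation depends on $k$ and on the sheet, and we may assume that it converges as $k\to\infty$. Over any compact subset of the sheet, for large $k$, the corresponding part of $\vP_k$ is then a graph
\[
\big(z,\ \delta_kw_k\big),\qquad\delta_kw_k\to0\ \text{ in }C^\infty_{loc}.
\]
At the point corresponding to $\psi_k(p)$ we have $Dw_k=0$, and so $\delta_k|w_k|=|\vP_k^\perp|\le C\delta_k$. By (\ref{ptk}), $D^2w_k$ and $D^3w_k$ are locally bounded. A subsequence of $w_k$ therefore converges in $C^2_{loc}$ to some $w$. As $(z,\delta_kr\partial_rw_k)$ is tangent to the graph, we obtain, locally uniformly,
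\begin{equation}\label{lin}
\delta_k^{-1}\vI_k\to(0,D^2w),\qquad\delta_k^{-1}\vP_k^\perp\to(0,\ w-r\partial_rw).
\end{equation}

\medskip
\noindent{\bf Step 2: only the critical mode survives.}
Take $\vX=(0,\varphi)$ in (\ref{var}), with $\varphi$ compactly supported in the sheet. The last two terms are $O(\delta_k^2)$. Dividing by $\delta_k$ and passing to the limit gives $\int\langle\Delta\varphi,\Delta w\rangle=0$, so $w$ is biharmonic. By (\ref{ptk}) and (\ref{lin}), $|w-r\partial_rw|\le Cr$ on the whole sheet. Lemma \ref{liou} shows that on the $j$-th sheet
\[
w=\ell_j(z)\log r+\tilde\ell_j(z).
\]

\medskip
\noindent{\bf Step 3: the critical mode vanishes.}
Fix $\eta\in C^\infty(\R)$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[1,+\infty)$. The function $\xi=\eta(\log|\vP_k|)$ is smooth on the whole closed surface, so (\ref{poho}) applies. The integrand is supported in $\{|\log|\vP_k||\le1\}$, which the graphs cover for large $k$. It is invariant under rotations, so we may compute it on each sheet in the coordinates of Step 1. With $s=\log r$,
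\[
\Delta\xi\to\frac{\eta''(s)}{r^2},\qquad\nabla\xi\to\frac{\eta'(s)}r\,\partial_r,\qquad\vP_k^\top\to r\,\partial_r .
\]
By (\ref{lin}) and (\ref{mode}), the three terms in (\ref{poho}), divided by $\delta_k^2$, converge uniformly on the $j$-th sheet to
\[
-\eta''\,\frac{|\ell_j(z)|^2}{r^4},\qquad-2\eta'\,\frac{|\ell_j(z)|^2}{r^4},\qquad\eta'\,\frac{|\ell_j(z)|^2}{r^4}.
\]
The limiting area element is $r^2\,ds\,d\theta$, and $\int_\R(\eta''+\eta')\,ds=1$. Therefore
\[
0=-\sum_{j=1}^J\int_0^{2\pi d_j}|\ell_j(e^{i\theta})|^2\,d\theta .
\]
Every $\ell_j$ vanishes, so $w$ is linear on every sheet and both limits in (\ref{lin}) are zero. This gives $\delta_k^{-2}E_k(0,1)\to0$, contradicting the definition of $\delta_k$.
\hfill$\blacksquare$

\section{Proof of theorem \ref{main}}\label{final}

By (\ref{GB}) we have $\int|\vI_k|^2\,dvol\le\Lambda$ for some $\Lambda$. Take $\eps\le\eps_1$ as in theorem \ref{decay} and apply proposition \ref{split}. Summing the estimate of theorem \ref{decay} over dyadic radii gives
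\[
\int_{\{R\alpha^i_k\le|\vP_k-x^i_k|\le\beta^i_k/R\}}|\vI_k|^2\,dvol\le CR^{-\gamma},
\]
with $C$ independent of $k$ and $R$. Hence (\ref{sum}) becomes
\begin{equation}\label{noloss}
\lim_{k\to+\infty}W(\vP_k)=\sum_vW(\vF_v).
\end{equation}

It remains to put the right-hand side in the form (\ref{identity}). Each $\vF_v$ has $\vI\in L^2$ and inherits the bounds (\ref{area}) and (\ref{perp}).

If $\vF_v$ is bounded, it has finite area. By theorem \ref{branch} it is a branched immersion of $Z_v$.

If $\vF_v$ is unbounded, translate it so that the origin is not in the closure of its image. This is possible because that closure adds only finitely many points to the image. Set $\zeta=\iota\circ\vF_v$. The area of $\zeta$ is $\int|\vF_v|^{-4}\,dvol$, which is finite by (\ref{area}). Its second fundamental form is in $L^2$ by (\ref{inv}) and (\ref{perp}). So $\zeta$ is a branched immersion of $Z_v$, Willmore away from the punctures, and $\vF_v$ is a branched immersion with ends. Since $\vF_v=\iota\circ\zeta$, formulas (\ref{inv}) and (\ref{simon}) give
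\begin{equation}\label{corr}
W(\vF_v)=W(\zeta)-4\pi\Theta_\zeta(0).
\end{equation}

By section \ref{DM}, the components of $Z$ are the $\tilde\Sigma^l$ and finitely many spheres. On $\tilde\Sigma^l$ we call the limit $\vP^l_\infty$. On the spheres we call the bounded limits $\omega_j$ and the inversions of the unbounded ones $\zeta_t$. Then (\ref{noloss}) and (\ref{corr}) give (\ref{identity}).
\hfill$\blacksquare$

\medskip
\noindent{\bf Proof of remark \ref{ends}.}
The assertion about closing the ends is (\ref{corr}). For the other assertion, fix $l$. Let $\vF:M\to\R^m\setminus P$ be the limit, from Step 3 of proposition \ref{split}, which has $\vP^l_\infty$ as a component. Choose a closed ball disjoint from $\vF(M)\cup P$. For large $k$ the images of the rescaled immersions miss this ball, and we compose them with the inversion about its centre.

The new immersions are Willmore and uniformly bounded, and they induce the same conformal classes. They have the same energy, by (\ref{inv}) and (\ref{simon}). Away from finitely many points of $\tilde\Sigma^l$ they converge to the inversion of $\vP^l_\infty$. Their diameters are thus comparable to $1$. When the construction is applied to them, this bounded map appears, up to a similarity, as the limit on $\tilde\Sigma^l$ at the first scale.
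\hfill$\square$

\end{document}
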